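\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{de}[theo]{Definition}
\newtheorem*{main}{Main Theorem}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\bd}{\partial_\infty}
\DeclareMathOperator{\cdim}{cdim}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\diam}{diam}

\title{Topological and capacity dimensions of the boundaries of hyperbolic $\Out(F_N)$-graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Gromov boundaries of the free splitting graph, the cyclic splitting graph, the free factor graph and the intersection graph of $F_N$ have topological dimension at most $2N-4$. We also bound their capacity dimensions linearly in $N$. It follows that all four graphs have finite asymptotic dimension, at most $2N-3$ in the case of the free factor graph.
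\end{abstract}

\tableofcontents

\section*{Introduction}

The curve graph of a surface is hyperbolic \cite{MM} but locally infinite. Bell--Fujiwara \cite{BeF} showed that its asymptotic dimension is nevertheless finite, a fact which Bestvina--Bromberg--Fujiwara \cite{BBF} used to prove the same for the mapping class group. Gabai \cite{Gab} bounded the topological dimension of the boundary of the curve graph, and Bestvina--Bromberg \cite{BB} strengthened this to a bound on its capacity dimension. By a theorem of Buyalo \cite{Buy}, this gives a linear bound on the asymptotic dimension of the curve graph.

For $\Out(F_N)$, the role of the curve graph is shared by the \emph{free splitting graph} $FS_N$, the \emph{cyclic splitting graph} $FZ_N$, the \emph{free factor graph} $FF_N$ and the \emph{intersection graph} $I_N$. Bestvina--Horbez--Wade \cite{BHW} proved that
$$\dim\bd I_N\le 2N-3,\qquad \dim\bd FF_N\le 2N-2,\qquad \dim\bd FZ_N\le 3N-5 .$$
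They left open the case of $FS_N$, as well as the finiteness of the capacity dimensions of the boundaries and of the asymptotic dimensions of the graphs. To our knowledge, their bounds have not been improved and these questions have remained open. We lower all three bounds and answer these questions.

\begin{main}
Let $N\ge 2$.
\begin{enumerate}
\item The boundaries of $FS_N$, $FZ_N$, $FF_N$ and $I_N$ have topological dimension at most $2N-4$.
\item The boundaries of $FF_N$ and $I_N$ have capacity dimension at most $2N-4$. Those of $FS_N$ and $FZ_N$ have capacity dimension at most $3N-5$.
\item The graphs $FF_N$ and $I_N$ have asymptotic dimension at most $2N-3$. The graphs $FS_N$ and $FZ_N$ have asymptotic dimension at most $3N-4$.
\end{enumerate}
\end{main}

The number $2N-3$ is the virtual cohomological dimension of $\Out(F_N)$ \cite{CV}. The bounds for $FF_2$, the Farey graph, are attained. We do not prove that any of the bounds is optimal when $N\ge 3$.

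We now outline the proof. It takes place among simplicial trees, and does not use the descriptions of the boundaries by $\mathbb R$-trees.

\paragraph*{Canonical fold sequences.} To each free splitting $S$ we assign a sequence of Stallings folds from a fixed base point to $S$. The folds are ordered by a rule which commutes with collapsing: if $S'$ is a collapse of $S$, then the sequence of $S'$ is obtained by collapsing the sequence of $S$. Collapsing a fold sequence is the \emph{combing} of Handel--Mosher \cite{HM13}. The new point is that the sequences can be chosen coherently for all splittings at once.

\paragraph*{Levels and covers.} As $S$ moves in $FS_N$, its sequence therefore changes only through the disappearance and appearance of edges. The \emph{level} of an edge measures how far $S$ must move for this edge to disappear. Using the Two Over All Theorem of Handel--Mosher \cite{HM22}, we show that the low levels occurring along a sequence, away from its end, are concentrated at boundedly many scales. So in a fixed finite list of thresholds, there is always one which is far from every level. Collapsing the edges below that threshold gives a sequence which does not change when $S$ moves a bounded amount. Each threshold thus provides one color in a cover of the boundary. Low-level edges play a role similar to that of the faces of train-track polyhedra in \cite{Gab,BB}.

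\paragraph*{The topological dimension.} For $FS_N$ and $FZ_N$, a further argument is needed to reach $2N-4$. We use Skora's contraction of outer space to map $\bd X\times[0,1]$ to the $(2N-3)$-dimensional spine with small fibers. This is modelled on the theory of $\mathcal Z$-set boundaries, see Bestvina--Mess \cite{BM} and Guilbault--Moran \cite{GM}.

\paragraph*{Organization of the paper.} Section~\ref{s-back} collects the results we quote. Canonical sequences are constructed in Section~\ref{s-can}, and levels are studied in Section~\ref{s-lev}. We bound the capacity dimension in Section~\ref{s-cap} and the topological dimension in Section~\ref{s-top}. Section~\ref{s-end} assembles the proof.

\paragraph*{Remaining questions.} As noted in \cite{BHW}, Gabai's work gives the lower bound $\frac{3N}{2}-3$ for $\dim\bd FF_N$ and $\dim\bd FZ_N$ when $N$ is even. In rank $4$, each of these dimensions is therefore $3$ or $4$. Is $\dim\bd FF_N=2N-4$ in every rank? We also leave open whether $3N-5$ can be lowered in the second assertion, and whether $\Out(F_N)$ itself has finite asymptotic dimension.

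\section{Background on the graphs and their boundaries}\label{s-back}

\subsection{Splittings and folds}

A \emph{splitting} is a minimal action of $F_N$ on a nontrivial simplicial tree with trivial edge stabilizers, up to equivariant homeomorphism. Its \emph{vertices} are the points of valence at least $3$, and its \emph{edges} are the arcs between consecutive vertices. It is \emph{Grushko} if the action is free. A segment between two vertices is \emph{full} if it contains a translate of every edge.

A \emph{collapse} $\kappa:S\to S'$ contracts the edges in a proper invariant subgraph. It sends vertices to vertices, and the surviving edges of $S$ correspond bijectively to the edges of $S'$. Every splitting is a collapse of a Grushko splitting. The graph $FS_N$ has the splittings as vertices and the collapses as edges. We denote its metric by $d$.

Let $f:G\to S$ be an equivariant piecewise linear map between splittings which is injective on edges. Two directions at a vertex lie in the same \emph{gate} if they have the same image. Two distinct directions in one gate form an \emph{illegal turn}. A path is \emph{legal} if $f$ is injective on it. The map $f$ is \emph{foldable} if there are at least three gates at every vertex. It then sends vertices to vertices, and edges to unions of edges.

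To \emph{fold} an illegal turn $(e,e')$ of a foldable map is to identify equivariantly the maximal initial segments of $e$ and $e'$ with the same image. This factors $f$ as $G\to G^+\to S$, where both maps are foldable and $d(G,G^+)\le2$. Any succession of such folds ends at $S$ after finitely many steps, and the maps between its terms are foldable. See \cite[Section 2]{HM13} for these facts.

\begin{theo}[Handel--Mosher \cite{HM13}]\label{t-qg}
The graph $FS_N$ is hyperbolic. Let $G\to G'\to S$ be equivariant piecewise linear maps between splittings, whose composition is injective on edges and has at least two gates at every vertex. Then $G'$ lies at uniformly bounded distance from any geodesic from $G$ to $S$.
\end{theo}

The version with two gates is in \cite[Appendix]{BF14b} and \cite{HM14}. We need it only in Section~\ref{s-top}. The next statement is part of the Two Over All Theorem.

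\begin{theo}[Handel--Mosher \cite{HM22}]\label{t-toa}
There is an integer $\Delta\ge1$, depending only on $N$, with the following property. If $n\ge1$ and $G\to G'$ is foldable with $d(G,G')\ge n\Delta$, then the image of some edge of $G$ contains at least $2^{n-1}$ translates of every edge of $G'$.
\end{theo}

Each edge of a splitting $S$ partitions $\bd F_N$ into two clopen sets, and this partition is unchanged by a collapse in which the edge survives. Let $\zeta$ be a triple of distinct points of $\bd F_N$. Its \emph{center} $c_S(\zeta)$ is the unique vertex of $S$ which lies, for every edge, on the side containing at least two points of $\zeta$. If $S$ is Grushko, this is the center of the tripod spanned by $\zeta$. In general it is the image of that center under a collapse from a Grushko splitting. For every collapse $\kappa:S\to S'$ we have
\begin{equation}\label{e-center}
\kappa(c_S(\zeta))=c_{S'}(\zeta).
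\end{equation}

\subsection{The other three graphs}

We use the definitions of $FZ_N$, $FF_N$ and $I_N$ given in \cite[Section 1]{BHW}. From now on $X$ is any one of the four graphs, and $\pi:FS_N\to X$ is the usual projection (the identity if $X=FS_N$). The graph $X$ is hyperbolic, and there is $L\ge1$ such that:
\begin{itemize}
\item[(P1)] $\pi$ is $L$-Lipschitz and has $L$-dense image;
\item[(P2)] the image of a geodesic of $FS_N$ lies in the $L$-neighborhood of any geodesic of $X$ with the same endpoints;
\item[(P3)] if $X$ is $FF_N$ or $I_N$, two splittings with a common nontrivial elliptic element have images at distance at most $L$.
\end{itemize}
For hyperbolicity, (P1) and (P2), see \cite{BF14a,KR} for $FF_N$, \cite{Man} for $FZ_N$, and \cite{Man2} and \cite[Section 4]{DT} for $I_N$. (When $N=2$, the first three graphs are naturally quasi-isometric to the Farey graph and $I_2$ is bounded.) Property (P3) holds because the smallest free factor containing the common element is elliptic in both splittings.

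Fix a basis $a_1,\dots,a_N$ of $F_N$, and let $o\in FS_N$ be its Cayley tree. We write $|S|=d_X(\pi o,\pi S)$, and denote by $(\cdot|\cdot)$ the Gromov product in $X\cup\bd X$ based at $\pi o$. We equip $\bd X$ with a visual metric $\varrho$, comparable to $e^{-a(\cdot|\cdot)}$ for some $a>0$.

\subsection{Dimensions}

A metric space $Z$ has \emph{capacity dimension} $\cdim Z\le n$ if there is $c>0$ such that, for all small $s>0$, it has an open cover of multiplicity at most $n+1$, mesh at most $s$ and Lebesgue number at least $cs$. A metric space has \emph{asymptotic dimension} at most $n$ if, for every $r$, it has a uniformly bounded cover such that each ball of radius $r$ meets at most $n+1$ members. We use the following facts.
\begin{itemize}
\item[(D1)] If $Z$ is a bounded metric space, then $\dim Z\le\cdim Z$ \cite[Theorem 2.2]{LS}.
\item[(D2)] If $Z$ is a nonempty metric space, then $\dim(Z\times[0,1])=\dim Z+1$ \cite{Mor}.
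\item[(D3)] If $Y$ is a visual hyperbolic space, then $\asdim Y\le\cdim\bd Y+1$ \cite[Theorem 1.1]{Buy}.
\end{itemize}
Here \emph{visual} means that every point is uniformly close to a uniform quasi-geodesic ray issued from a fixed base point. No properness is required in (D3).

\section{Canonical fold sequences}\label{s-can}

In this section we attach a fold sequence to every splitting, and prove that this assignment commutes with collapses (Proposition~\ref{p-nat}).

\subsection{Collapsing a foldable map}

Let $f:G\to S$ be foldable and let $\kappa:S\to S'$ be a collapse. Subdivide $G$ to make $f$ simplicial, and contract the pieces whose images are contracted by $\kappa$. We obtain a splitting $G^\kappa$ and a map $f^\kappa:G^\kappa\to S'$. As a splitting, $G^\kappa$ is the collapse of $G$ along those edges $e$ for which $\kappa f(e)$ is a point. Legal segments of $G$ project to legal segments or points.

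\begin{lemma}[compare {\cite[Section 4]{HM13}}]\label{l-comb}
The map $f^\kappa$ is foldable.
\end{lemma}

\begin{proof}
Let $v$ be a vertex of $G^\kappa$. If its stabilizer is nontrivial, then the translates of a direction at $v$ under this stabilizer lie in distinct gates, because $S'$ has trivial edge stabilizers. Otherwise the preimage of $v$ in $G$ is a finite tree containing a vertex of $G$. Take three legal rays issued from that vertex in distinct gates. They leave this finite tree through three directions with distinct images in $S'$.
\end{proof}

\subsection{The construction}

Let $*$ be the identity vertex of the Cayley tree $o$. For a splitting $S$, put
$$p_S=c_S(a_1^{+\infty},a_1^{-\infty},a_2^{+\infty}).$$
Map $o$ equivariantly to $S$ by sending $*$ to $p_S$ and each edge to a segment. Collapsing the edges which are sent to points gives a map $f_S:G_0\to S$.

If $S$ is Grushko, then $G_0=o$. The segments from $p_S$ to $a_1p_S$, $a_1^{-1}p_S$ and $a_2p_S$ start towards $a_1^{+\infty}$, $a_1^{-\infty}$ and $a_2^{+\infty}$ respectively, so $f_S$ is foldable. By \eqref{e-center}, every collapse $\kappa:S\to S'$ satisfies
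\begin{equation}\label{e-init}
f_{S'}=(f_S)^\kappa .
\end{equation}
Lemma~\ref{l-comb} then shows that $f_S$ is foldable for every $S$.

Fix once and for all an enumeration $g_1,g_2,\dots$ of $F_N$. We keep the notation $*$ for the image of $*$ in any quotient of $o$.

\begin{de}[Canonical sequence]
The \emph{canonical sequence} of $S$ is the fold sequence $G_0\to G_1\to\dots\to G_n=S$ defined as follows. Start with $f_S:G_0\to S$. Given $G_i\to S$, take the least $k$ such that the segment $[*,g_k*]\subseteq G_i$ is not legal, and fold the first illegal turn along it. Stop if there is no such $k$.
\end{de}

Every turn is crossed by a translate of one of these segments, so the process stops exactly when it reaches $S$. The $G_i$ are called the \emph{terms} of $S$, and each comes with its map to $S$. Note that $d(o,G_0)\le1$.

\begin{prop}\label{p-nat}
Let $\kappa:S\to S'$ be a collapse, and let $G_0,\dots,G_n$ be the canonical sequence of $S$. Then $G_0^\kappa,\dots,G_n^\kappa$, with their maps to $S'$, form the canonical sequence of $S'$, possibly with repetitions.
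\end{prop}

\begin{proof}
The initial terms agree by \eqref{e-init}. Assume that $G_i^\kappa$ is a term of $S'$, and let $f:G_i\to S$ be the map to $S$. Let $(e,e')$ be the turn folded in $G_i$, found along $[*,g_k*]$, and let $\sigma=f(e)\cap f(e')$.

If $\kappa(\sigma)$ is a point, the fold only identifies pieces which are contracted in $G_i^\kappa$. Thus $G_{i+1}^\kappa=G_i^\kappa$.

Otherwise $e$ and $e'$ survive, and form an illegal turn of $G_i^\kappa$ along $[*,g_k*]$. In $G_i$, the segments $[*,g_j*]$ with $j<k$ are legal, and so is the part of $[*,g_k*]$ preceding the turn. They remain legal in $G_i^\kappa$. Hence $(e,e')$ is the turn selected by the rule for $S'$. The images of $e$ and $e'$ in $S'$ intersect exactly in $\kappa(\sigma)$, so folding this turn produces $G_{i+1}^\kappa$.

Finally, $G_n^\kappa=S'$.
\end{proof}

\section{Levels of edges}\label{s-lev}

A \emph{marked splitting} is a pair $(S,\sigma)$, where $\sigma$ is a segment between two possibly equal vertices of $S$. Two marked splittings are \emph{adjacent} if there is a collapse from one to the other which maps segment onto segment.

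\begin{de}[Level]
The \emph{level} $\lambda(S,\sigma)\in\mathbb N\cup\{\infty\}$ is the least length of a chain of adjacent marked splittings from $(S,\sigma)$ to one whose segment is a point. If $\gamma$ is an edge or a legal segment in a term of $S$, its \emph{level} $\lambda(\gamma)$ is the level of its image in $S$.
\end{de}

Levels are invariant under translation by $F_N$, and those of adjacent marked splittings differ by at most $1$. They are also monotone: if $\tau\subseteq\sigma$, then $\lambda(S,\tau)\le\lambda(S,\sigma)$. Indeed, a subsegment can be carried along a chain, by projecting it under each collapse and lifting it to a subsegment in the opposite direction.

Put $C_0=4\Delta+4$ and $\varphi(\ell)=C_0\ell+\Delta+3$. This section is devoted to the following statement.

\begin{prop}\label{p-scales}
Let $S$ be a Grushko splitting and $\ell\ge1$ an integer. Let $G$ be a term of $S$ with $d(G,S)\ge\varphi(\ell)$. Let $H\subseteq G$ be the union of the edges of level at most $\ell$, and let $h$ be the number of orbits of edges in $H$.
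\begin{enumerate}
\item We have $H\ne G$. If $H/F_N$ is not a forest, some nontrivial element is elliptic both in a collapse of $G$ and in a splitting at distance at most $\varphi(\ell)$ from $S$.
\item We have $h\le 3N-5$. If $H/F_N$ is a forest, then $h\le 2N-4$.
\item There are integers $\mu_1,\dots,\mu_h$ such that every edge of level at most $\ell$, in $G$ or in an earlier term, has its level in one of the intervals $[\mu_i,\varphi(\mu_i)]$.
\end{enumerate}
\end{prop}

We need two lemmas. The first is an analogue of the nesting arguments for train-tracks in \cite{MM}.

\begin{lemma}\label{l-full}
Let $S$ be any splitting, and let $\gamma$ be a full legal segment in a term $G$ of $S$. Then $\lambda(\gamma)>d(G,S)/C_0$.
\end{lemma}

\begin{proof}
For a marked splitting $(S,\sigma)$, let $k(S,\sigma)$ be the maximum of $d(G,S)$ over the terms $G$ which contain a full legal segment mapping into $\sigma$. Put $k(S,\sigma)=-\infty$ if there is no such term, as happens when $\sigma$ is a point. We claim that if one of two adjacent marked splittings has $k\ge C_0$, then passing to the other lowers $k$ by at most $C_0$. By induction on $n\geq 0$, the claim shows that $k(S,\sigma)\ge nC_0$ implies $\lambda(S,\sigma)\ge n+1$, which proves the lemma.

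Let $\kappa:(S,\sigma)\to(S',\sigma')$ be a collapse. A full legal segment in a term $G$ of $S$ projects to a full legal segment in $G^\kappa$, which is a term of $S'$ by Proposition~\ref{p-nat}. Hence $k(S',\sigma')\ge k(S,\sigma)-2$.

For the other direction, assume that $k'=k(S',\sigma')\ge C_0$, and let $\gamma'\subseteq G'$ realize this value. By Proposition~\ref{p-nat}, we have $G'=G^\kappa$ for some term $f:G\to S$ of $S$. Moreover $d(G,S)\ge k'-2\ge4\Delta+2$. Let $P$ be the first term after $G$ with $d(G,P)\ge3\Delta$, and let $Q$ be the first term after $P$ with $d(P,Q)\ge\Delta$. Consecutive terms are at distance at most $2$, so $P$ and $Q$ exist and $d(G,Q)\le4\Delta+2$.

By Theorem~\ref{t-toa}, some edge of $P$ has full image in $Q$, and the image in $P$ of some edge $E$ of $G$ contains three translates of that edge. Thus the image of $E$ in $Q$ contains three full legal segments $\alpha_1,\alpha_2,\alpha_3$, in this order and with disjoint interiors. Their images in $S$ are full. In particular, the images of $\alpha_1$ and $\alpha_3$ contain edges $\epsilon_1$ and $\epsilon_3$ which survive under $\kappa$.

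It follows that $E$ projects to an edge of $G'$. As $\gamma'$ is full, we may translate $E$ so that this edge lies in $\gamma'$. Then $\kappa f(E)\subseteq\sigma'=\kappa(\sigma)$, so the surviving edges $\epsilon_1$ and $\epsilon_3$ lie in $\sigma$. The image of $\alpha_2$ lies between them, hence in $\sigma$. Therefore $k(S,\sigma)\ge d(Q,S)\ge k'-C_0$.
\end{proof}

The second lemma says that edges which can be made to disappear separately can be made to disappear together.

\begin{lemma}\label{l-together}
Let $S,\ell,G,H$ be as in Proposition~\ref{p-scales}. There are a splitting $S^*$ with $d(S,S^*)\le\varphi(\ell)$ and an equivariant map $G\to S^*$ which is constant on each component of $H$. Moreover, every legal segment contained in $H$ has level at most $\varphi(\ell)$.
\end{lemma}

\begin{proof}
Let $P$ be the last term with $d(P,S)\ge C_0\ell+\Delta+1$, and let $Q$ be the last term with $d(Q,S)\ge C_0\ell$. Then $G,P,Q$ occur in this order, possibly with $G=P$, and
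$$d(P,S)\le C_0\ell+\Delta+2,\qquad d(Q,S)\le C_0\ell+1 .$$
So $d(P,Q)\ge\Delta$, and some edge $E$ of $P$ has full image in $Q$ by Theorem~\ref{t-toa}. Lemma~\ref{l-full} gives $\lambda(E)>\ell$. By monotonicity, $E$ is not contained in the image of any edge of $H$. Let $S^*$ be obtained from $P$ by collapsing all edges outside the orbit of $E$. Then $d(S,S^*)\le\varphi(\ell)$, and the composition $G\to P\to S^*$ is constant on each component of $H$.

Let $[v,w]\subseteq H$ be a legal segment. Choose three legal rays issued from $v$ in distinct gates, and let $\zeta$ be the triple of their endpoints in $\bd G=\bd F_N$. Define $\zeta'$ in the same way at $w$. These tripods embed in $P$ and in $S$. Therefore the image of $[v,w]$ in $S$ is $[c_S(\zeta),c_S(\zeta')]$, while $c_{S^*}(\zeta)=c_{S^*}(\zeta')$. Now mark each splitting $U$ on a geodesic from $S$ to $S^*$ by the segment $[c_U(\zeta),c_U(\zeta')]$. By \eqref{e-center} this is a chain of adjacent marked splittings, so $\lambda([v,w])\le d(S,S^*)$.
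\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-scales}]
The splitting $S^*$ is not a point, so $H\ne G$. If $H/F_N$ contains a loop, the corresponding element is elliptic in $S^*$ and in the splitting obtained from $G$ by collapsing $H$. This proves the first assertion.

The term $G$ is Grushko because it maps to $S$. It is not the last term, so it has an illegal turn. The vertex of this turn has at least three gates, hence valence at least $4$. An Euler characteristic count shows that $G/F_N$ has at most $2N-3$ vertices and at most $3N-4$ edges. The second assertion follows.

Let $\mu_1,\dots,\mu_h$ be the levels of the orbits of edges in $H$. Let $e$ be an edge of level at most $\ell$ in $G$ or in an earlier term. Its image in $G$ is a legal segment. Let $\mu$ be the largest level of an edge in this segment. Monotonicity gives $\mu\le\lambda(e)\le\ell$, so $\mu$ is one of the $\mu_i$. Lemma~\ref{l-together}, applied with $\mu$ in place of $\ell$, gives $\lambda(e)\le\varphi(\mu)$.
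\end{proof}

\section{Bounding the capacity dimension}\label{s-cap}

Put $J=2N-3$ if $X$ is $FF_N$ or $I_N$, and $J=3N-4$ if $X$ is $FS_N$ or $FZ_N$.

\begin{prop}\label{p-cdim}
We have $\cdim\bd X\le J-1$.
\end{prop}

Fix $t\ge0$. We shall cover $\bd X$ at scale $e^{-at}$ by $J$ families of disjoint sets. All constants in this section are independent of $t$.

\subsection{Labels}

Given an integer $\rho\ge1$ and a term $G$ of a splitting $S$, let $G[\rho]$ be the result of collapsing all edges of $G$ of level at most $\rho$. This is a splitting or a point.

\begin{de}[Label]
The \emph{label} $\Lambda_\rho(S)$ is the first $G[\rho]$ along the canonical sequence of $S$ which is a splitting and satisfies $|G[\rho]|\ge t$. It is undefined if there is none.
\end{de}

\begin{lemma}\label{l-label}
Let $r\ge0$ and $\rho\ge r+1$ be integers, and let $G$ be a term of $S$. Assume that $G[\rho]$ is a splitting with $|G[\rho]|\ge t$, and that no edge of $G$ or of an earlier term has level in $(\rho-r,\rho+r]$. Then $\Lambda_\rho$ is defined and constant on the ball of radius $r$ about $S$ in $FS_N$.
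\end{lemma}

\begin{proof}
We argue by induction on $r$, the case $r=0$ being clear. Let $r\ge1$, and let $S'$ be adjacent to $S$, the collapse going in either direction. Proposition~\ref{p-nat} matches the terms of $S$ with those of $S'$, preserving the order and allowing repetitions. Let $G'$ be a term of $S'$ matched with $G$.

In two matched terms, corresponding edges have levels differing by at most $1$. An edge which disappears under the collapse has level at most $1\le\rho-r$. Hence no edge of $G'$ or of an earlier term of $S'$ has level in $(\rho-r+1,\rho+r-1]$. Moreover, up to $G$ and $G'$, corresponding edges have their levels on the same side of $\rho$, so matched terms become equal once the edges of level at most $\rho$ are collapsed. Thus $\Lambda_\rho(S')=\Lambda_\rho(S)$, and $(S',G')$ satisfies the hypotheses with $r-1$ in place of $r$.
\end{proof}

\subsection{Choice of the thresholds}

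Let $A\subseteq FS_N$ be a union of geodesics issued from $o$. Such a set is uniformly quasiconvex. By hyperbolicity there are integers $B\geq 1$ and $r\ge2$, independent of $A$, such that:
\begin{itemize}
\item[(a)] a nearest point to $y$ in $A$ lies within distance $r$ of any geodesic $[o,y]$;
\item[(b)] if a geodesic $[y,y']$ stays at distance at least $B$ from $A$, then nearest points to $y$ and $y'$ in $A$ are at distance at most $r-2$.
\end{itemize}
With this value of $r$, define
$$\rho_1=r+1,\qquad \rho_{j+1}=\varphi(\rho_j+r)+r,\qquad \ell=\rho_J+r,\qquad R=L(\varphi(\ell)+8).$$

\begin{lemma}\label{l-color}
Let $S$ be a Grushko splitting with $|S|\ge t+R-2L$. For some $j\in\{1,\dots,J\}$, the label $\Lambda_{\rho_j}$ is defined and constant on the ball of radius $r$ about $S$.
\end{lemma}

\begin{proof}
Let $G$ be the first term of $S$ with $|G|\ge t+L$. Then $|G|\le t+3L$, so
$$d_X(\pi G,\pi S)\ge L(\varphi(\ell)+3).$$
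In particular $d(G,S)\ge\varphi(\ell)$, and Proposition~\ref{p-scales} applies. If $X$ is $FF_N$ or $I_N$, then $H/F_N$ is a forest: otherwise its first assertion and (P3) would give $d_X(\pi G,\pi S)\le L(\varphi(\ell)+2)$. So in all cases $h\le J-1$.

Consider the $J$ intervals $W_j=(\rho_j-r,\rho_j+r]$, all of which lie in $[1,\ell]$. If $[\mu,\varphi(\mu)]$ meets $W_j$, then $\varphi(\mu)\le\rho_{j+1}-r$, so it meets no later $W_{j'}$. Each of the $h$ intervals in Proposition~\ref{p-scales} therefore meets at most one $W_j$. Hence some $W_j$ contains the level of no edge of $G$ or of an earlier term. Since $H\ne G$, the tree $G[\rho_j]$ is a splitting, and $|G[\rho_j]|\ge|G|-L\ge t$. Lemma~\ref{l-label} concludes the proof.
\end{proof}

\subsection{The covers}

\begin{proof}[Proof of Proposition~\ref{p-cdim}]
Let $A$ be the union of all geodesics in $FS_N$ from $o$ to splittings $y$ with $|y|\le t+R$. By (P2), we have $|\cdot|\le t+R+L$ on $A$. Put $C_1=R+2L+LB$. If $(\pi y|\pi y')\ge t+C_1$, then (P2) gives $|\cdot|\ge t+C_1-L$ along any geodesic $[y,y']$. Such a geodesic therefore stays at distance at least $B$ from $A$.

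Let $C_2$ be a constant exceeding $C_1$ by a large multiple of the hyperbolicity constant of $X$. For each $\xi\in\bd X$, use (P1) to choose $y_\xi\in FS_N$ with $(\pi y_\xi|\xi)\ge t+C_2$. Let $S_\xi$ be a Grushko splitting within distance $1$ of a nearest point to $y_\xi$ in $A$. Since $y_\xi\notin A$, this nearest point has a neighbor outside $A$, and so $|S_\xi|\ge t+R-2L$. Define partial functions on $\bd X$ by
$$\Lambda^j(\xi)=\Lambda_{\rho_j}(S_\xi),\qquad 1\le j\le J.$$

If $(\xi|\eta)\ge t+C_2$, then $(\pi y_\xi|\pi y_\eta)\ge t+C_1$, and (b) gives $d(S_\xi,S_\eta)\le r$. By Lemma~\ref{l-color}, for each $\xi$ there is therefore some $j$ such that
\begin{equation}\label{e-leb}
\Lambda^j\text{ is defined and constant on }\{\eta:(\xi|\eta)\ge t+C_2\}.
\end{equation}

Now suppose that $\Lambda^j(\xi)=\Gamma$. The splitting $\Gamma$ is within distance $1$ of a term of $S_\xi$. By Theorem~\ref{t-qg} and (a), it is at bounded distance from a geodesic $[o,y_\xi]$. Since $|\Gamma|\ge t$, property (P2) shows that $(\pi\Gamma|\xi)$ is at least $t$ minus a constant. Hence there is a constant $C_3$ such that
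\begin{equation}\label{e-mesh}
\Lambda^j(\xi)=\Lambda^j(\eta)\quad\Longrightarrow\quad(\xi|\eta)\ge t-C_3 .
\end{equation}

Consider the interiors of the fibers of $\Lambda^1,\dots,\Lambda^J$. This family has multiplicity at most $J$. By \eqref{e-leb}, it covers $\bd X$ and has Lebesgue number at least a fixed positive multiple of $e^{-at}$. By \eqref{e-mesh}, its mesh is at most a fixed multiple of $e^{-at}$. As $t$ is arbitrary, the proposition follows.
\end{proof}

\section{Bounding the topological dimension}\label{s-top}

\begin{prop}\label{p-dim}
We have $\dim\bd X\le2N-4$.
\end{prop}

We may assume that $\bd X$ is nonempty. Put $Y=\bd X\times[0,1]$, with the maximum of the two metrics. We know from Proposition~\ref{p-cdim}, (D1) and (D2) that $n=\dim Y$ is finite, and we shall prove that $n\le2N-3$.

\subsection{Mapping to the spine}

Let $K$ be the spine of outer space, a simplicial complex of dimension $2N-3$ \cite{CV}. Forgetting the metric sends each point of outer space to a Grushko splitting. We again write $\pi$ for the resulting map to $X$. The map $\pi:K\to X$ has $2L$-dense image, and sends the open star of a vertex to a set of diameter at most $2L$. The retraction of outer space onto $K$ changes the underlying splitting at most by a collapse.

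\begin{lemma}\label{l-contract}
There is a constant $C$ such that every nonempty compact set $Q\subseteq K$ is null-homotopic in a set $Q'\subseteq K$ with $\diam\pi(Q')\le2\diam\pi(Q)+C$.
\end{lemma}

\begin{proof}
Choose a basis of $F_N$ whose Cayley tree $T$ is obtained by collapsing some point of $Q$. For $S$ in unprojectivized outer space $cv_N$, construct the foldable map $f_S:T\to S$ as in Section~\ref{s-can}, using this basis. Give $T$ the metric for which $f_S$ is isometric on edges. The morphism $f_S$ varies continuously with $S$: by \eqref{e-center}, the distances between translates of $p_S$ are linear functions of the edge lengths on each closed simplex.

Skora's deformation, as presented in \cite[Sections 3 and 4]{GL}, factors $f_S$ through morphisms $T\to S_u\to S$. Here $S_u\in cv_N$ depends continuously on $(S,u)\in cv_N\times[0,1]$, with $S_0=T$ and $S_1=S$. Projectivizing, and then contracting the open simplex of $T$, we get a null-homotopy of $Q$ in outer space. By Theorem~\ref{t-qg} and (P2), the point $\pi S_u$ is uniformly close to a geodesic from $\pi T$ to $\pi S$. It remains to compose with the retraction onto $K$.
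\end{proof}

For $\xi\in\bd X$ and $s\ge0$, choose a vertex $w\in X$ with $(w|\xi)\ge s$, far enough from $\pi o$. Let $z(\xi,s)$ be the point at distance $s$ from $\pi o$ on a geodesic to $w$. Hyperbolicity gives a constant $C_4$ such that:
\begin{itemize}
\item[(i)] if $(\xi|\eta)\ge s$ and $|s-s'|\le1$, then $d_X(z(\xi,s),z(\eta,s'))\le C_4$;
\item[(ii)] if $d_X(z(\xi,s),z(\eta,s'))\le b$, then $|s-s'|\le b$ and $(\xi|\eta)\ge s-b-C_4$.
\end{itemize}

\begin{lemma}\label{l-approx}
There is a constant $D$ such that, for every continuous function $\theta:Y\to[0,\infty)$, there is a continuous map $g:Y\to K$ with
$$d_X\big(\pi g(\xi,u),\,z(\xi,\theta(\xi,u))\big)\le D\qquad\text{for all }(\xi,u)\in Y.$$
\end{lemma}

\begin{proof}
Write $Z(\xi,u)=z(\xi,\theta(\xi,u))$. By (i), every point of $Y$ has a neighborhood whose image under $Z$ has diameter at most $2C_4$. Refine these neighborhoods to a locally finite open cover of multiplicity at most $n+1$, and let $\mathcal N$ be its nerve.

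Send the vertex of $\mathcal N$ corresponding to a set $V$ to a point of $K$ whose projection is within $2L+1$ of $Z(V)$. The vertices of any simplex then have projections at uniformly bounded distance from one another. Extend the map over the successive skeleta of $\mathcal N$ using Lemma~\ref{l-contract}. There are at most $n$ steps, so the projection of every simplex has diameter bounded independently of $\theta$. Let $g$ be the composition of this map with the map $Y\to\mathcal N$ given by a partition of unity.
\end{proof}

\subsection{Refining an open cover}

\begin{proof}[Proof of Proposition~\ref{p-dim}]
Let $\mathcal U$ be an open cover of $Y$. Since $[0,1]$ is compact, there is a $1$-Lipschitz function $\varepsilon:\bd X\to(0,1]$ such that, for all $(\xi,u)\in Y$, the open ball of radius $\varepsilon(\xi)$ about $(\xi,u)$ lies in a member of $\mathcal U$. For a large constant $M\geq 1$, put
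$$\theta(\xi,u)=\frac{M(1+u)}{\varepsilon(\xi)},$$
and let $g:Y\to K$ be given by Lemma~\ref{l-approx}.

Suppose that $g(\xi,u)$ and $g(\eta,u')$ lie in the open star of one vertex of $K$. Write $\varepsilon=\varepsilon(\xi)$ and $b=2D+2L$. By (ii),
$$|\theta(\xi,u)-\theta(\eta,u')|\le b\qquad\text{and}\qquad\varrho(\xi,\eta)\le c\,e^{-aM/\varepsilon},$$
where $b$ and $c$ do not depend on $M$. Choose $M>b+1$ so large that $c\,e^{-aM/x}\le x^2/(4M)$ for all $x\in(0,1]$. Then $\varrho(\xi,\eta)\le\varepsilon^2/(4M)<\varepsilon/2$. Hence $\varepsilon(\eta)\ge\varepsilon/2$, and
$$\left|\frac{M}{\varepsilon}-\frac{M}{\varepsilon(\eta)}\right|\le\frac{2M\varrho(\xi,\eta)}{\varepsilon^2}\le\frac12 .$$
It follows that $M|u-u'|/\varepsilon\le b+1$, so $|u-u'|<\varepsilon$. Thus $(\eta,u')$ lies in the ball of radius $\varepsilon$ about $(\xi,u)$.

The preimages under $g$ of the open stars of the vertices of $K$ therefore form an open refinement of $\mathcal U$. Its multiplicity is at most $\dim K+1=2N-2$. So $\dim Y\le2N-3$, and (D2) gives $\dim\bd X\le2N-4$.
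\end{proof}

\section{Proof of the main theorem}\label{s-end}

\begin{proof}
The first assertion is Proposition~\ref{p-dim}, and the second is Proposition~\ref{p-cdim}.

The third assertion is clear for the bounded graph $I_2$. In all other cases, $\Out(F_N)$ acts coboundedly on $X$ and has a loxodromic element. Every point of $X$ is then uniformly close to a translate of a fixed bi-infinite quasi-geodesic. It is hence uniformly close to a quasi-geodesic ray from $\pi o$ to one of the two ends of that translate. So $X$ is visual, and (D3) gives
$$\asdim X\le\cdim\bd X+1\le J .$$
This is $2N-3$ for $FF_N$ and $I_N$, and $3N-4$ for $FS_N$ and $FZ_N$.
\end{proof}

\end{document}
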